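\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathcal T}
\newcommand{\C}{\mathcal C}
\newcommand{\U}{\mathcal U}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\nwp}[1]{\Vert #1\Vert_{wp}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\sys}{\mathrm{sys}_{wp}}
\newcommand{\ssm}{\smallsetminus}

\title[WP length, fibered faces and systoles]{Weil--Petersson translation length on fibered faces and the systole of moduli space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Weil--Petersson analogue of Fried's theorem on entropy. Over a fibered face of a hyperbolic $3$--manifold, the inverse square of the Weil--Petersson translation length of the monodromy extends to a continuous concave function. In particular, the fibers that satisfy a given bound on normalized translation length are the primitive lattice points of a convex cone. We also show that normalized translation length, unlike normalized entropy, can stay bounded at the boundary of the face. As a result, the Weil--Petersson systole of the moduli space of genus $g$ surfaces with $n$ punctures is comparable to $(g+n)^{-1/2}$, uniformly in $g$ and $n$.
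\end{abstract}

\maketitle

\section{Introduction}

Let $S=S_{g,n}$ be the orientable surface of genus $g$ with $n$ punctures. A pseudo-Anosov mapping class $\phi$ of $S$, which may permute the punctures, has a translation length $\nwp\phi$ for the Weil--Petersson (WP) metric on the Teichm\"uller space $\T(S)$. It also has a translation length $\Vert\phi\Vert_T$ for the Teichm\"uller metric, equal to its entropy. We are interested in how $\nwp\phi$ behaves when the surface is allowed to vary. Following Leininger, Minsky, Souto and Taylor \cite{LMST}, set
\[
\Phi_{wp}(L)=\big\{\phi\colon S\to S \text{ pseudo-Anosov} \ :\ \sqrt{|\chi(S)|}\,\nwp\phi\le L\big\},
\]
where $S$ ranges over all surfaces, and call $\sqrt{|\chi(S)|}\,\nwp\phi$ the \emph{normalized WP length}.

The corresponding set for the Teichm\"uller metric, defined by a bound on $|\chi(S)|\,\Vert\phi\Vert_T$, is described by two theorems. Farb, Leininger and Margalit \cite{FLM} showed that its elements, once punctured at their singularities, are monodromies of finitely many $3$--manifolds. Fried \cite{Fried} determined how entropy varies among the fibrations of one manifold: its reciprocal extends to a concave function on each fibered cone. The main result of \cite{LMST} is a WP version of the first theorem. It says that the mapping tori of the elements of $\Phi_{wp}(L)$ arise from finitely many manifolds by Dehn filling along curves that are level or transverse to the fibers. We prove a WP version of the second.

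Let $M$ be an orientable hyperbolic $3$--manifold of finite volume, closed or cusped, and let $\C\subset H^1(M;\R)$ be the open cone on a fibered face of the Thurston norm ball. A primitive integral class $\alpha\in\C$ determines a fiber $S_\alpha$ and a monodromy $\phi_\alpha$.

\begin{theorem}[Concavity]\label{T:concave}
There is a unique continuous function $\mathfrak w\colon\C\to(0,\infty)$, homogeneous of degree $-\frac12$, with
\[
\mathfrak w(\alpha)=\nwp{\phi_\alpha}
\]
for every primitive integral $\alpha\in\C$. The function $1/\mathfrak w^2$ is concave.
\end{theorem}

Write $\mathfrak n$ for the Thurston norm. It is linear on $\C$, and $\mathfrak n(\alpha)=|\chi(S_\alpha)|$.

\begin{corollary}\label{C:cone}
With this notation:
\begin{enumerate}
\item Normalized WP length extends continuously to the open fibered face, and its square is convex there.
\item For each $L$, the classes $\alpha\in\C$ with $\phi_\alpha\in\Phi_{wp}(L)$ are exactly the primitive integral points of the convex cone $\{\mathfrak n\,\mathfrak w^2\le L^2\}$.
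\item If $\alpha,\beta\in\C$ and $\alpha+\beta$ are primitive integral classes, then
\[
\frac1{\nwp{\phi_{\alpha+\beta}}^2}\ \ge\ \frac1{\nwp{\phi_\alpha}^2}+\frac1{\nwp{\phi_\beta}^2}.
\]
\end{enumerate}
\end{corollary}

\begin{remark}
Two bounds on $\nwp{\phi_\alpha}$ were available before. Linch's inequality \cite{Linch} bounds it above in terms of entropy; this was applied over fibered faces, and extended to compositions with Dehn twists, in \cite{LMST}. The inequality of Brock--Bromberg \cite{BB} and Kojima--McShane \cite{KM}, whose constant was recently improved by Rudd \cite{Rudd}, bounds it below in terms of volume. Together they show that normalized WP length is bounded above and below on compact subsets of the open face. They do not show that it converges along a projectively convergent sequence of fibers. Fried's methods, and McMullen's \cite{McM}, use the fact that a single pseudo-Anosov flow determines the Teichm\"uller axes of all the $\phi_\alpha$. No such description of WP axes is known, and our proof does not need one.
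\end{remark}

Our second result concerns the \emph{WP systole} $\sys(g,n)$, the infimum of $\nwp\phi$ over the pseudo-Anosov mapping classes of $S_{g,n}$. The volume inequality gives $\sys(g,n)\ge c/\sqrt{g+n}$ \cite{BB}. Matching upper bounds follow from Linch's inequality wherever there are maps with entropy $O(1/(g+n))$. Such maps are known for closed surfaces \cite{Penner}, for spheres \cite{HK}, for fixed $n$ \cite{Yazdi}, and along rational rays in the $(g,n)$--plane \cite{Val}. However, Tsai \cite{Tsai} proved that for fixed $g\ge2$ the least entropy has order $(\log n)/n$, so this method cannot give a bound better than $(\log n)/\sqrt n$. We show that the logarithm is absent from the WP systole.

\begin{theorem}[Systole]\label{T:systole}
There are universal constants $c,C>0$ such that, whenever $3g-3+n\ge1$,
\[
\frac{c}{\sqrt{g+n}}\ \le\ \sys(g,n)\ \le\ \frac{C}{\sqrt{g+n}}.
\]
\end{theorem}

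So for large $L$ the set $\Phi_{wp}(L)$ meets every mapping class group that contains a pseudo-Anosov. Almost all of the examples can be found in a single manifold.

\begin{theorem}\label{T:one manifold}
There are a constant $L$ and infinitely many one-cusped hyperbolic $3$--manifolds $M_k$ with the following property. For every $g\ge2$ and $n\ge3$, each $M_k$ has a fibration with fiber $S_{g,n}$ and monodromy in $\Phi_{wp}(L)$.
\end{theorem}

The examples in \cite{LMST} are obtained by composing maps of bounded normalized entropy with Dehn twists. By Tsai's theorem there are no such maps to start from when $g$ is fixed and $n$ is large, so Theorem~\ref{T:one manifold} exhibits a different source of short WP geodesics. It also shows where the analogy with Fried's theorem ends, since normalized entropy always tends to infinity at the boundary of a fibered face.

\begin{corollary}\label{C:boundary}
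There is a fibered face of a one-cusped hyperbolic $3$--manifold, and a sequence of fibers over it converging projectively to its boundary, whose monodromies have bounded normalized WP length.
\end{corollary}

\subsection{Outlines}
Section~\ref{S:background} collects what we need about the WP metric and fibered faces. Theorem~\ref{T:concave} is proved in Section~\ref{S:concave}. Theorems~\ref{T:systole} and~\ref{T:one manifold} are proved in Section~\ref{S:systole}, which does not depend on Section~\ref{S:concave}.

\subsubsection*{Proof of Theorem~\ref{T:concave} (outline)}
Suppose that $\alpha$, $\beta$ and $\gamma=\alpha+\beta$ are primitive classes whose fibers are cross sections of one flow. The orbit space of this flow in a $\Z^2$--cover of $M$ is an infinite surface $\Sigma$ with a $\Z^2$--action, and $\Sigma$ is an infinite cyclic cover of all three fibers. A cyclic cover of $S_\gamma$ of large degree $K$ can be assembled from $K$ fundamental domains for $S_\alpha$ followed by $K$ fundamental domains for $S_\beta$. We give the first block a conformal structure from the axis of $\phi_\alpha$, and the second block one from the axis of $\phi_\beta$. An element of $\Z^2$ acts on the blocks as lifts of $\phi_\alpha^p$ and $\phi_\beta^q$, and on the whole surface as a lift of $\phi_\gamma^{p+q}$. The two seams contribute a negligible amount to its displacement as $K\to\infty$. Since passing to a cover of degree $K$ multiplies squared translation length by exactly $K$, we obtain
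\[
(p+q)^2\nwp{\phi_\gamma}^2\le p^2\nwp{\phi_\alpha}^2+q^2\nwp{\phi_\beta}^2 .
\]
Optimizing over $p$ and $q$ gives concavity, and continuity follows from concavity. The use of abelian covers is familiar from \cite{Fried,McM}. The splicing is modeled on the laminates used in the calculus of variations to derive convexity from quasiconvexity \cite{Morrey}.

\subsubsection*{Proof of Theorem~\ref{T:one manifold} (outline)}
Take a genus two translation surface $Y$ with one horizontal cylinder and two vertical ones. In $Y\times S^1$, drill out the horizontal core curve and perform surgery on the vertical ones at another level. A link complement of this kind appears in \cite[Example 1]{LMST}. The fibers we use are cyclic covers of $Y$ with a row of punctures along the horizontal curve. The monodromy slides this row, applies a deck transformation, and twists about two vertical curves. For $N$ comparable to $g+n$, its $N$th power is made of one shear along horizontal cylinders and one along vertical cylinders. By pinching the cylinders first, we perform each shear within WP distance $O(\sqrt{g+n})$, however large the shear is.

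\section{Background}\label{S:background}

\subsection{The Weil--Petersson metric}
Let $X\in\T(S)$ have complete hyperbolic metric $\sigma$ and area form $dA=\sigma^2$. The cotangent space at $X$ is the space $Q(X)$ of holomorphic quadratic differentials with at most simple poles at the punctures, and the WP conorm is given by $\int|q|^2/\sigma^2$. For a bounded Beltrami differential $\mu$, let $\nwp\mu$ be the dual norm of the tangent vector it represents, and put $\Vert\mu\Vert_2^2=\int|\mu|^2\,dA$.

We will specify points of $\T(S)$ by measurable conformal structures of bounded distortion. A piecewise $C^1$ path $\zeta^t$ of such structures has a tangent Beltrami differential $\mu^t$. Its value at a point of $S$ depends only on the path of structures at that point.

The WP metric is geodesically convex, its completion is $\mathrm{CAT}(0)$, and every pseudo-Anosov has an axis in $\T(S)$; see \cite{DW,Wol2}. An isometry that translates a geodesic line by $D$ has translation length $D$. In particular $\nwp{\phi^j}=|j|\,\nwp\phi$ for pseudo-Anosov $\phi$. We record three standard facts in the form we need.

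\begin{lemma}\label{L:norm}
We have $\nwp\mu=\inf_v\Vert\mu-\bar\partial v\Vert_2$, where $v$ ranges over the smooth, compactly supported vector fields on $X$. In particular $\nwp\mu\le\Vert\mu\Vert_2$.
\end{lemma}

\begin{proof}
By Weyl's lemma, the $L^2$ orthogonal complement of the differentials $\bar\partial v$ consists of the differentials $\bar q/\sigma^2$ with $q$ holomorphic and $\int|q|^2/\sigma^2<\infty$. This integral is finite exactly when $q\in Q(X)$. The infimum is the norm of the projection of $\mu$ to the complement, which is $\nwp\mu$.
\end{proof}

\begin{lemma}\label{L:cover}
Let $\phi$ be pseudo-Anosov, and let $\tilde\phi$ be a lift of $\phi^j$ to a regular cover $\tilde S\to S$ of finite degree $D$. Then $\nwp{\tilde\phi}^2=Dj^2\nwp\phi^2$.
\end{lemma}

\begin{proof}
The lifts of the harmonic Beltrami differentials $\bar q/\sigma^2$ are exactly the harmonic differentials invariant under the deck group. So the pullback map $\T(S)\to\T(\tilde S)$ multiplies lengths by $\sqrt D$, and its image is open in the fixed set of a group of isometries. The image is therefore totally geodesic. The axis of $\phi$ maps to a geodesic line, which $\tilde\phi$ translates by $\sqrt D\,|j|\,\nwp\phi$.
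\end{proof}

\begin{lemma}\label{L:path}
Fix a conformal structure on a neighborhood of the punctures of $S$, making it a union of punctured disks, and call it standard. Let $f$ be an orientation-preserving diffeomorphism of $S$ that is conformal near the punctures, and let $\epsilon>0$. There is a piecewise smooth path $\zeta^t$, $0\le t\le1$, of smooth conformal structures, all standard outside one compact set, with
\[
\zeta^1=f_*\zeta^0\qquad\text{and}\qquad\int_0^1\nwp{\mu^t}^2\,dt\le\nwp f^2+\epsilon .
\]
\end{lemma}

\begin{proof}
Fill in the punctures with marked points. Choose a smooth path in $\T(S)$ from some $X$ to $fX$ whose length is close to $\nwp f$, and lift it to a smooth path of conformal structures from $\zeta^0$ to $\zeta'$. Holomorphic coordinates at the marked points can be chosen to vary smoothly. So, after an isotopy, all of these structures are standard near the marked points.

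Now $f_*\zeta^0$ is the image of $\zeta'$ under a diffeomorphism that is conformal near the marked points and isotopic to the identity relative to them. The isotopy can be taken to be conformal near the marked points, because the groups of conformal germs and of orientation-preserving smooth germs both retract to the rotations. Pushing $\zeta'$ forward by the isotopy joins it to $f_*\zeta^0$ by a path that is constant in $\T(S)$. Traverse the first path at constant speed in time $1-\delta$, and the second in time $\delta$, with $\delta$ small.
\end{proof}

We will also use the Schwarz lemma repeatedly: a holomorphic map between hyperbolic surfaces does not increase the area form.

\subsection{Bounds from entropy and volume}
The first inequality below is due to Linch \cite{Linch}. The second is due to Brock--Bromberg \cite{BB}; see also \cite{KM}. We write $M_\phi$ for the mapping torus.

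\begin{theorem}\label{T:bounds}
For every pseudo-Anosov $\phi\colon S\to S$,
\[
\nwp\phi\le\sqrt{2\pi|\chi(S)|}\;\Vert\phi\Vert_T
\qquad\text{and}\qquad
\vol(M_\phi)\le\tfrac32\sqrt{2\pi|\chi(S)|}\;\nwp\phi .
\]
\end{theorem}

\begin{theorem}\label{T:entropy}
The least entropy of a pseudo-Anosov on $S_{g,n}$ is $O(1/(g+n))$ when $g=0$ \cite{HK}, and when $g\ge2$ and $n\le2$ \cite{Penner,Yazdi}. For each fixed $g\ge2$ it is bounded below by a positive multiple of $(\log n)/n$ for $n\ge3$ \cite{Tsai}.
\end{theorem}

\subsection{Fibered cones}
Regard the hyperbolic manifold $M$ as the interior of a compact manifold $\overline M$ whose boundary is empty or a union of tori.

\begin{theorem}[Thurston \cite{Th1}]\label{T:thurston}
There are finitely many fibered cones, and every fibration of $M$ belongs to one of them. Each is an open convex cone on which $\mathfrak n$ is linear. Every real class in a fibered cone is represented by a closed $1$--form that vanishes nowhere on $\overline M$ and restricts to a nowhere vanishing form on $\partial\overline M$. A primitive integral class $\alpha$ in the cone has a connected fiber, with $|\chi(S_\alpha)|=\mathfrak n(\alpha)$.
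\end{theorem}

\begin{theorem}[Fried \cite{Fried}; see also \cite{McM}]\label{T:fried}
The function $\alpha\mapsto1/\Vert\phi_\alpha\Vert_T$ extends to a positive, continuous, concave function on each fibered cone. The extension is homogeneous of degree one and tends to zero at the boundary of the cone.
\end{theorem}

\section{Concavity on fibered cones}\label{S:concave}

Fix $M$ and $\C$ as in Theorem~\ref{T:concave}. If $M$ is closed, all references to ends and punctures in this section can be ignored.

\subsection{A common flow}
Concavity is a local property, so we need a common transverse flow only near each class.

\begin{lemma}\label{L:flow}
Each $\xi\in\C$ lies in an open convex cone $\U\subset\C$ for which there are a smooth vector field $V$ on $M$ and closed $1$--forms $\omega_\alpha$, representing and depending linearly on $\alpha\in H^1(M;\R)$, such that:
\begin{enumerate}
\item $\omega_\alpha(V)>0$ for all $\alpha\in\U$;
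\item each end of $M$ has the form $T\times[0,\infty)$, with $T$ a flat torus, and there $V$ is a constant field tangent to $T$ and each $\omega_\alpha$ is pulled back from a constant form on $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Represent $\xi$ by a form $\omega_\xi$ as in Theorem~\ref{T:thurston}. A nowhere vanishing closed $1$--form on a torus is constant for a suitable flat structure. Choose a collar of $\partial\overline M$ whose lines are tangent to $\ker\omega_\xi$. As $\omega_\xi$ is closed, on the collar it is pulled back from the boundary. Choose $V$ as in (2) with $\omega_\xi(V)=1$. Extend $\xi$ to a basis of $H^1(M;\R)$, and represent the other basis elements by closed forms, adjusted by exact forms so as to satisfy (2). Then (1) holds for all $\alpha$ near $\xi$, and so on the cone over a small ball about $\xi$.
\end{proof}

Fix such a $\U$. Let $\alpha\ne\beta$ be primitive integral classes in $\U$, let $a,b$ be positive integers, and write
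\[
a\alpha+b\beta=m\gamma
\]
with $m>0$ and $\gamma\in\U$ primitive. Let $G\cong\Z^2$ be the quotient of $H_1(M;\Z)$ by the common kernel of $\alpha$ and $\beta$. We write $G$ multiplicatively and regard $\alpha,\beta,\gamma$ as surjections $G\to\Z$. The next three subsections prove the following inequality.

\begin{proposition}\label{P:main}
For every $\psi\in G$,
\[
m\,\gamma(\psi)^2\nwp{\phi_\gamma}^2\ \le\ a\,\alpha(\psi)^2\nwp{\phi_\alpha}^2+b\,\beta(\psi)^2\nwp{\phi_\beta}^2 .
\]
\end{proposition}

\subsection{The orbit space}
Let $\widetilde M\to M$ be the cover with deck group $G$, and let $\Sigma$ be the space of orbits of the lift of $V$. For $\theta\in\{\alpha,\beta,\gamma\}$, choose a primitive $u_\theta\colon\widetilde M\to\R$ of $\omega_\theta$, and a generator $h_\theta$ of $\ker\theta\subset G$. The function $\omega_\theta(V)$ is bounded between positive constants, so every orbit meets $u_\theta^{-1}(0)$ exactly once. Thus $\Sigma\cong u_\theta^{-1}(0)$ is a smooth connected surface on which $G$ acts by diffeomorphisms, and
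\[
\Sigma/\langle h_\theta\rangle=S_\theta .
\]
An element $\psi\in G$ induces on $S_\theta$ the power $\phi_\theta^{\pm\theta(\psi)}$ of the monodromy.

Let $\Sigma_r\subset\Sigma$ consist of the orbits that do not lie over the sets $T\times(r,\infty)$. It is $G$--invariant, and its image in each $S_\theta$ is compact. On the ends of $M$ the flow is by isometries of the flat product metric. Hence $\Sigma\ssm\Sigma_0$ carries a $G$--invariant flat metric, whose conformal structure we call \emph{standard}. In each $S_\theta$ it makes the ends into half-infinite cylinders, that is, punctured disks.

For surjections $\theta,\theta'\colon\Z^2\to\Z$, the numbers $|\theta(h_{\theta'})|$ and $|\theta'(h_\theta)|$ both equal $|\det(h_\theta,h_{\theta'})|$. So we may choose signs to have $\beta(h_\alpha)=-\alpha(h_\beta)=d>0$. Put
\[
H=h_\alpha^ah_\beta^b .
\]
Then $m\gamma(H)=-abd+abd=0$. Moreover $|\alpha(H)|=bd$, while $|\alpha(h_\gamma)|=|\gamma(h_\alpha)|=bd/m$. Hence $H=h_\gamma^{\pm m}$. For $K\ge1$ the surface
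\[
S_K=\Sigma/\langle H^K\rangle
\]
is therefore a cyclic cover of $S_\gamma$ of degree $mK$. By Lemma~\ref{L:cover}, the translation length of $\psi\in G$ on $\T(S_K)$ satisfies
\begin{equation}\label{E:lower}
\nwp{\psi\colon S_K\to S_K}^2=mK\,\gamma(\psi)^2\nwp{\phi_\gamma}^2 .
\end{equation}

Let $\Sigma^+$ be the set of orbits that meet $\{u_\alpha\le0\le u_\beta\}$, and let $\Sigma^-$ be its complement.

\begin{lemma}\label{L:half}
For $\theta\in\{\alpha,\beta\}$ we have $h_\theta\Sigma^+\subset\Sigma^+$. The set $D_\theta=\Sigma^+\ssm h_\theta\Sigma^+$ is a fundamental domain for $\langle h_\theta\rangle$, and every compact subset of $\Sigma$ meets only finitely many of its translates. For every $\psi\in G$ and every $r$, the set $(\Sigma^+\triangle\,\psi\Sigma^+)\cap\Sigma_r$ has compact closure.
\end{lemma}

\begin{proof}
Both $u_\alpha$ and $u_\beta$ increase along orbits. So in the model $\Sigma=u_\alpha^{-1}(0)$ we have $\Sigma^+=\{u_\beta\ge0\}$, and $h_\alpha$ adds $d$ to $u_\beta$. In the model $\Sigma=u_\beta^{-1}(0)$ we have $\Sigma^+=\{u_\alpha\le0\}$, and $h_\beta$ subtracts $d$ from $u_\alpha$. This proves the assertions about $h_\theta$ and $D_\theta$.

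In the first model, $\psi$ acts by a deck transformation followed by flowing for a bounded time. It therefore changes $u_\beta$ by a bounded amount, and $u_\beta$ is bounded on $\Sigma^+\triangle\,\psi\Sigma^+$. Finally, $u_\beta$ is proper on $\Sigma_r$, since $\Sigma_r/\langle h_\alpha\rangle$ is compact.
\end{proof}

\subsection{Splicing conformal structures}
Fix $\psi\in G$ and $\epsilon>0$. For $\theta\in\{\alpha,\beta\}$, apply Lemma~\ref{L:path} to the map that $\psi$ induces on $S_\theta$, and lift the result to $\Sigma$. We obtain a path $\zeta_\theta^t$ of $h_\theta$--invariant conformal structures, all standard outside some $\Sigma_r$, with
\begin{equation}\label{E:paths}
\zeta_\theta^1=\psi_*\zeta_\theta^0,\qquad\int_0^1\nwp{\mu_\theta^t}^2\,dt\le\theta(\psi)^2\nwp{\phi_\theta}^2+\epsilon .
\end{equation}
Here the norm of $\mu_\theta^t$ is taken on the quotient $X_\theta^t=(S_\theta,\zeta_\theta^t)$.

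Put $g_K=h_\alpha^{aK}$. By Lemma~\ref{L:half}, the set $\Sigma^+\ssm H^K\Sigma^+$ is a fundamental domain for $\langle H^K\rangle$. It is the disjoint union of the two \emph{blocks}
\[
A_K=\Sigma^+\ssm g_K\Sigma^+=\bigsqcup_{j=0}^{aK-1}h_\alpha^jD_\alpha,
\qquad
B_K=g_K\Sigma^+\ssm H^K\Sigma^+=\bigsqcup_{j=0}^{bK-1}g_Kh_\beta^jD_\beta .
\]
We call the terms of these unions \emph{tiles}. Define $\zeta_K^t$ to be the $H^K$--invariant conformal structure that equals $\zeta_\alpha^t$ on $A_K$ and $(g_K)_*\zeta_\beta^t$ on $B_K$. It is measurable, has bounded distortion on $S_K$, and is standard outside $\Sigma_r$. So it defines a point $X_K^t\in\T(S_K)$. The tangent Beltrami differentials $\mu_K^t$ are supported in $\Sigma_r$ and are bounded pointwise, independently of $K$ and $t$.

The two seams look the same for all large $K$. To state this, let $\zeta_{\beta\alpha}^t$ be the structure on $\Sigma$ that equals $\zeta_\beta^t$ on $\Sigma^-$ and $\zeta_\alpha^t$ on $\Sigma^+$. Define $\zeta_{\alpha\beta}^t$ by exchanging $\alpha$ and $\beta$. For every compact $Z\subset\Sigma$ and all large $K$,
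\begin{equation}\label{E:seams}
\zeta_K^t=\zeta_{\beta\alpha}^t\ \text{ on }Z,\qquad\zeta_K^t=(g_K)_*\zeta_{\alpha\beta}^t\ \text{ on }g_KZ .
\end{equation}
Indeed, for large $K$ the set $Z\cap\Sigma^+$ lies in $A_K$. The set $Z\cap\Sigma^-$ lies in $H^{-K}B_K=h_\beta^{-bK}\Sigma^+\ssm\Sigma^+$, where the structure is $(h_\beta^{-bK})_*\zeta_\beta^t=\zeta_\beta^t$. Similarly $g_K(Z\cap\Sigma^+)\subset B_K$, while $g_K(Z\cap\Sigma^-)\subset A_K$, where the structure is $\zeta_\alpha^t=(g_K)_*\zeta_\alpha^t$.

For fixed $t$ and $Z$, it follows that
\begin{equation}\label{E:area}
\text{the image of $Z\cup g_KZ$ in $X_K^t$ has bounded hyperbolic area as $K\to\infty$.}
\end{equation}
To see this, cover $Z$ by finitely many compact subsets of relatively compact conformal disks for $\zeta_{\beta\alpha}^t$. By \eqref{E:seams} these disks map holomorphically to $X_K^t$ for large $K$, and the Schwarz lemma applies. The same argument with $\zeta_{\alpha\beta}^t$ handles $g_KZ$.

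\subsection{Estimating the displacement}
We bound the distance from $X_K^0$ to $X_K^1$, and then the distance from $X_K^1$ to $\psi X_K^0$.

\begin{lemma}\label{L:speed}
For each $t$ at which the paths are differentiable,
\[
\limsup_{K\to\infty}\frac1K\nwp{\mu_K^t}^2\le a\nwp{\mu_\alpha^t}^2+b\nwp{\mu_\beta^t}^2 .
\]
\end{lemma}

\begin{proof}
We drop $t$ from the notation and fix $\eta>0$. For $\theta\in\{\alpha,\beta\}$, Lemma~\ref{L:norm} provides a compactly supported vector field $v_\theta$ on $X_\theta$ such that $\nu_\theta=\mu_\theta-\bar\partial v_\theta$ satisfies
\[
\Vert\nu_\theta\Vert_2^2\le\nwp{\mu_\theta}^2+\eta .
\]
Using a partition of unity, write the lift of $v_\theta$ to $\Sigma$ as $\sum_{j\in\Z}(h_\theta^j)_*w_\theta$, with $w_\theta$ smooth and compactly supported. Enlarge $r$ so that $\Sigma_r$ contains the supports of $w_\alpha$ and $w_\beta$.

Let $v_K$ be the sum of those fields $(h_\alpha^j)_*w_\alpha$ that are supported in the interior of $A_K$, together with those fields $(g_Kh_\beta^j)_*w_\beta$ that are supported in the interior of $B_K$. It defines a smooth compactly supported vector field on $X_K$. The differential $\nu_K=\mu_K-\bar\partial v_K$ is supported in the image of $\Sigma_r$ and is bounded pointwise independently of $K$. By Lemma~\ref{L:norm}, $\nwp{\mu_K}\le\Vert\nu_K\Vert_2$.

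Call a tile \emph{deep} if it is not among the first $J$ or the last $J$ tiles of its block. We claim that if $J$ is large, independently of $K$, then on each deep tile $D\subset A_K$:
\begin{enumerate}
\item $\nu_K$ equals the lift of $\nu_\alpha$;
\item on $D\cap\Sigma_r$, the hyperbolic area form of $X_K$ is at most $1+\eta$ times the lift of that of $X_\alpha$.
\end{enumerate}
Statement (1) holds because the support of $w_\alpha$ meets only finitely many translates of $D_\alpha$. For (2), choose $R$ with $\coth^2(R/2)\le1+\eta$, and give $\Sigma$ the complete hyperbolic metric lifted from $X_\alpha$. The $R$--neighborhood of $D_\alpha\cap\Sigma_r$ has compact closure. So for large $J$ the $R$--neighborhood of $D\cap\Sigma_r$ lies in $A_K$. For each $z\in D\cap\Sigma_r$, the ball of radius $R$ about a lift of $z$ to the hyperbolic plane then maps holomorphically to $X_K$. At the center of this ball, its own Poincar\'e area form is $\coth^2(R/2)$ times that of the plane. Now (2) follows from the Schwarz lemma. The corresponding statements hold in $B_K$, with $\beta$ in place of $\alpha$.

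The deep tiles therefore contribute at most
\[
(1+\eta)\big(aK\Vert\nu_\alpha\Vert_2^2+bK\Vert\nu_\beta\Vert_2^2\big)
\]
to $\Vert\nu_K\Vert_2^2$. Modulo $\langle H^K\rangle$, the other $4J$ tiles meet $\Sigma_r$ inside $Z\cup g_KZ$, for a compact set $Z$ independent of $K$. By \eqref{E:area} their contribution is bounded. Divide by $K$, let $K\to\infty$, and then let $\eta\to0$.
\end{proof}

\begin{lemma}\label{L:close up}
We have $d_{wp}(X_K^1,\psi X_K^0)=o(\sqrt K)$ as $K\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{E:paths}, and because $G$ is abelian, $\psi_*\zeta_K^0$ is the $H^K$--invariant structure that equals $\zeta_\alpha^1$ on $\psi A_K$ and $(g_K)_*\zeta_\beta^1$ on $\psi B_K$. So it is defined in the same way as $\zeta_K^1$, with $\psi\Sigma^+$ in place of $\Sigma^+$. The two structures therefore agree outside the $\langle H^K\rangle$--orbit of $W\cup g_KW$, where $W$ is the closure of $(\Sigma^+\triangle\,\psi\Sigma^+)\cap\Sigma_r$. This set $W$ is compact by Lemma~\ref{L:half}.

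Join the two structures by moving, at each point of $\Sigma$, along the hyperbolic geodesic in the disk of conformal structures at that point, in unit time. By \eqref{E:seams}, for large $K$ this path does not depend on $K$ near $W$, nor near $g_KW$ once we pull back by $g_K$. Its tangent Beltrami differentials are thus uniformly bounded. The proof of \eqref{E:area} shows that, at each fixed time, their support has bounded area in $S_K$. So at each time the WP speed is bounded as $K\to\infty$. The speed is also $O(\sqrt K)$ uniformly in time, since the total area of $S_K$ is $2\pi mK|\chi(S_\gamma)|$. By dominated convergence, the length of the path is $o(\sqrt K)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:main}]
The functions $t\mapsto\frac1K\nwp{\mu_K^t}^2$ are uniformly bounded, again because the area of $S_K$ is $O(K)$. The Cauchy--Schwarz inequality, Fatou's lemma, Lemma~\ref{L:speed} and \eqref{E:paths} give
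\begin{align*}
\limsup_{K\to\infty}\frac1Kd_{wp}(X_K^0,X_K^1)^2
&\le\int_0^1\big(a\nwp{\mu_\alpha^t}^2+b\nwp{\mu_\beta^t}^2\big)\,dt\\
&\le a\,\alpha(\psi)^2\nwp{\phi_\alpha}^2+b\,\beta(\psi)^2\nwp{\phi_\beta}^2+(a+b)\epsilon .
\end{align*}
By Lemma~\ref{L:close up}, the same bound holds with $\psi X_K^0$ in place of $X_K^1$. On the other hand, \eqref{E:lower} gives $\frac1Kd_{wp}(X_K^0,\psi X_K^0)^2\ge m\,\gamma(\psi)^2\nwp{\phi_\gamma}^2$ for every $K$. Let $\epsilon\to0$.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{T:concave}]
Define $\mathfrak f$ on the rational points of $\C$ by $\mathfrak f(s\alpha)=s/\nwp{\phi_\alpha}^2$, for $\alpha$ primitive and $s>0$ rational. Let $\U$ be as in Lemma~\ref{L:flow}. Putting $p=a\,\alpha(\psi)$ and $q=b\,\beta(\psi)$, so that $p+q=m\,\gamma(\psi)$, we can rewrite Proposition~\ref{P:main} as
\[
\frac{(p+q)^2}{\mathfrak f(a\alpha+b\beta)}\le\frac{p^2}{\mathfrak f(a\alpha)}+\frac{q^2}{\mathfrak f(b\beta)} .
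\]
As $\psi$ varies, $(p,q)$ ranges over a subgroup of finite index in $\Z^2$. The inequality is homogeneous and continuous in $(p,q)$, so it holds for all real $p$ and $q$. Taking $p=\mathfrak f(a\alpha)$ and $q=\mathfrak f(b\beta)$ gives
\[
\mathfrak f(a\alpha+b\beta)\ge\mathfrak f(a\alpha)+\mathfrak f(b\beta).
\]
This is trivially true when $\alpha=\beta$ as well. By homogeneity, $\mathfrak f$ is concave on the rational points of $\U$, with respect to rational convex combinations.

Next we show that $\log\mathfrak f$ is locally Lipschitz. Fix a norm on $H^1(M;\R)$ and a ball whose $2\delta$--neighborhood lies in $\U$. Let $\theta\ne\theta'$ be rational points of the ball with $|\theta-\theta'|<\delta/2$. Choose a rational $\lambda$ with $\delta<\lambda|\theta-\theta'|<2\delta$. The point $\theta''=\theta+\lambda(\theta'-\theta)$ lies in $\U$, and $\theta'=(1-\frac1\lambda)\theta+\frac1\lambda\theta''$. Since $\mathfrak f(\theta'')>0$,
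\[
\mathfrak f(\theta')\ge\Big(1-\frac1\lambda\Big)\mathfrak f(\theta)\ge\Big(1-\frac{|\theta-\theta'|}\delta\Big)\mathfrak f(\theta).
\]
The same holds with $\theta$ and $\theta'$ exchanged, which proves the claim.

Thus $\mathfrak f$ has a unique continuous extension to $\U$, and this extension is positive, concave and homogeneous of degree one. The cones $\U$ cover $\C$, and the extensions agree on overlaps by continuity. A locally concave function on a convex set is concave. So $\mathfrak w=\mathfrak f^{-1/2}$ has the required properties. It is unique because rational rays are dense in $\C$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:cone}]
Normalized WP length is given by $\sqrt{\mathfrak n}\,\mathfrak w$, which is continuous and constant on rays. On the face $\mathfrak n=1$ its square is $1/\mathfrak f$, the reciprocal of a positive concave function, and this is convex. The set in (2) is $\{L^2\mathfrak f-\mathfrak n\ge0\}$, and $L^2\mathfrak f-\mathfrak n$ is concave. Part (3) is the superadditivity of $\mathfrak f$.
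\end{proof}

\section{Short geodesics in every moduli space}\label{S:systole}

\subsection{Shearing along cylinders}
The following estimate comes from the proof by Wolpert \cite{Wol1} and Chu \cite{Chu} that the WP metric is incomplete. The idea of pinching, twisting and unpinching is taken from \cite[Section 6]{LMST}. The \emph{modulus} of a flat cylinder is its height divided by its circumference.

\begin{lemma}\label{L:shear}
Let $X$ contain disjoint, conformally embedded, open flat cylinders of moduli $m_1,\dots,m_l$. Let $X'$ be obtained by cutting along their core circles and regluing by arbitrary translations, with the marking obtained by increasing the translations continuously from zero. Then
\[
d_{wp}(X,X')\le4\sqrt{2\pi\Lambda},\qquad\text{where }\Lambda=\sum_j\frac1{m_j}.
\]
In particular, this bound holds when $X'$ is the image of $X$ under any product of powers of the Dehn twists about the cores.
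\end{lemma}

\begin{proof}
Scale the cylinders to have height $1$, so that their circumferences add up to $\Lambda$. For $w\ge1$, let $X(w)$ be obtained by replacing each with a cylinder of the same circumference and height $w$. The Poincar\'e metric of such a cylinder has density $\frac\pi w\sec\frac{\pi y}w$, where $|y|<w/2$ is the height coordinate. By the Schwarz lemma, the middle halves $|y|\le w/4$ have total hyperbolic area at most $2\pi\Lambda/w$ in $X(w)$.

We can increase $w$ by stretching only the middle halves. The tangent Beltrami differential then has absolute value $1/w$ on them and vanishes elsewhere. By Lemma~\ref{L:norm}, the path $X(w)$ has speed at most $\sqrt{2\pi\Lambda}\,w^{-3/2}$, and so has length at most $2\sqrt{2\pi\Lambda}$. The same is true of $X'(w)$. Finally, we can pass from $X(w)$ to $X'(w)$ by shearing the middle halves, with Beltrami differentials of size $O(1/w)$. This path has length $O(w^{-3/2})$. Let $w\to\infty$.
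\end{proof}

\subsection{The manifolds}
Let $y_1,y_2$ be positive integers and put $n=2y_1+y_2$. Place three rectangles $R_1,R_2,R_3$, of height $1$ and widths $y_1,y_1,y_2$, side by side in a cyclic row. Glue the top of $R_1$ to the bottom of $R_2$, the top of $R_2$ to the bottom of $R_1$, and the top of $R_3$ to its own bottom. All the corners are identified to one point, so the result is a translation surface $Y$ of genus two.

The surface $Y$ has one horizontal cylinder, with core $c_0$ of length $n$. It has two vertical cylinders, with widths $y_1,y_2$ and cores $c_1,c_2$ of lengths $2,1$. The complement of $c_0\cup c_1\cup c_2$ is a single $12$--gon, so these curves fill $Y$.

For an integer $x\ge1$, consider the link in $Y\times\R/x\Z$ with components
\[
C_0=c_0\times\{0\},\qquad C_1=c_1\times\{x/2\},\qquad C_2=c_2\times\{x/2\}.
\]
Up to rescaling, this link does not depend on $x,y_1,y_2$. Let $M_\infty$ be its complement.

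\begin{lemma}\label{L:hyperbolic}
The manifold $M_\infty$ is hyperbolic.
\end{lemma}

\begin{proof}
The surfaces $(Y\ssm c_0)\times\{0\}$ and $(Y\ssm(c_1\cup c_2))\times\{x/2\}$ are incompressible, and they cut $M_\infty$ into two copies of $Y\times I$. So $M_\infty$ is irreducible.

Isotope an incompressible torus to meet these surfaces minimally. It does meet them, since $\pi_1Y$ contains no $\Z^2$, and they cut it into incompressible annuli. An annulus joining the two ends of $Y\times I$ would give an essential curve having zero intersection number with all the $c_i$, which is impossible. So each annulus is parallel to an annulus in one end of $Y\times I$. By minimality, the latter annulus contains a component of the link. It follows that the torus can be isotoped into a neighborhood of one component, and so it is peripheral.

Finally, $M_\infty$ has cusps and contains a closed incompressible surface of genus two, so it is not Seifert fibered. The lemma follows from Thurston's hyperbolization theorem \cite{Th2}.
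\end{proof}

Let $M_k$ be obtained from $M_\infty$ by $1/k$ filling along $C_1$ and $C_2$, with respect to the framing given by $Y\times\{x/2\}$. By the hyperbolic Dehn surgery theorem, $M_k$ is a one-cusped hyperbolic manifold for all large $k$, and these manifolds have infinitely many different volumes.

\subsection{The fibrations}
Given $g\ge2$ and $n\ge3$, put $x=g-1$. Choose $y_1,y_2$ with
\begin{equation}\label{E:widths}
2y_1+y_2=n,\qquad\gcd(y_1,y_2)=1,\qquad y_1,y_2\ge n/12 .
\end{equation}
For $n<12$, take $y_1=1$. For larger $n$, take $y_1=j$ if $n=3j\pm1$. If $n=3j$, take $y_1$ to be one of $j\pm1$ that is not divisible by $3$. In each case $y_1$ is coprime to $n$, and \eqref{E:widths} holds.

The horizontal coordinate on the rectangles defines a map $p\colon Y\to\R/\Z$. It has degrees $y_1$ and $y_2$ on the horizontal edges, so it is surjective on $\pi_1$. Let $\tau$ be the coordinate on $\R/x\Z$. Then
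\[
u=p+\tau\colon\ Y\times\R/x\Z\longrightarrow\R/\Z
\]
is a fibration. Its fiber $\hat Y=u^{-1}(0)$ projects to $Y$ as a connected cyclic cover of degree $x$, and so has genus $x+1=g$.

The curve $C_0$ is transverse to the fibers and meets each of them in $n$ points. Each of $C_1$ and $C_2$ lies in a fiber. The framing given by that fiber agrees with the one given by $Y\times\{x/2\}$, since one is carried to the other by a constant rotation in the $(p,\tau)$--plane. Surgery of slope $1/k$ on a curve in a fiber cuts along that fiber and reglues by the $k$th power of a Dehn twist; see \cite[Section 5.3]{LMST}. So $u$ induces a fibration of $M_k$ with fiber $S_{g,n}$. Let $\phi$ be its monodromy, which is pseudo-Anosov for large $k$.

To describe $\phi$, identify the infinite cyclic cover associated to $u$ with $\hat Y\times\R$, by sending $(z,s)$ to the point obtained from $z$ by adding $s$ to $\tau$. We refer to $s$ as \emph{time}. On $\hat Y$, the function $\tau$ satisfies $d\tau=-dp$. Let $\hat c_i\subset\hat Y$ be the preimage of $c_i$.
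\begin{itemize}
\item At time $s$, the preimage of $C_0$ is the set $P_s=\{z\in\hat c_0:\tau(z)+s\equiv0 \bmod x\}$. These $n$ points move along $\hat c_0$ at unit speed in the coordinate $p$.
\item Each vertical cylinder of $Y$ lifts to $x$ disjoint cylinders in $\hat Y$, and $\tau$ is constant on each vertical leaf. For $i=1,2$, the lifts of $C_i$ are the curves $c\times\{s\}$, where $c$ is a component of $\hat c_i$ and $\tau(c)+s\equiv x/2\bmod x$. There is one such lift in each half-open time interval of length one.
\end{itemize}

Set
\[
\vartheta=\frac n{x+n},\qquad h=\vartheta x=\frac{xn}{x+n}\le\min\{x,n\}.
\]
Give $\hat Y$ the flat metric obtained from that of $Y$ by dividing horizontal lengths by $h$. In this metric $\hat c_0$ has total length $xn/h=x+n$.

Let $X_s$ be the Riemann surface $\hat Y\ssm P_s$, marked by $S=\hat Y\ssm P_0$ by following the moving punctures. The generating deck transformation acts on $\hat Y$ by an isometry that takes $P_s$ to $P_{s+1}$. So the monodromy $\rho$ before surgery satisfies $\rho X_{s+1}=X_s$, if we take it to be the gluing map from time $1$ to time $0$. For an integer $N\ge1$, the surgery changes $\rho^N$ to
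\begin{equation}\label{E:power}
\phi^N=\rho^NT .
\end{equation}
Here $T$ is a product of powers of Dehn twists about the $2N$ curves of $S$ that are obtained by transporting to time $0$ the lifts of $C_1$ and $C_2$ with times in $(0,N]$.

\subsection{Bounding the translation length}
Assume that $x+n\ge50$, and let $N=\lfloor(x+n)/50\rfloor$.

\begin{lemma}\label{L:horizontal}
We have $d_{wp}(X_0,X_N)\le4\sqrt{8\pi(x+n)}$.
\end{lemma}

\begin{proof}
Each component of $\hat c_0$ is the core of a horizontal cylinder of height $1$, and divides it into two open cylinders of height $\frac12$ that contain no punctures. Sliding the punctures along the core amounts to shearing these two cylinders by opposite amounts. The reciprocals of the moduli of all these cylinders add up to $4(x+n)$. Apply Lemma~\ref{L:shear}.
\end{proof}

\begin{lemma}\label{L:vertical}
The $2N$ curves in \eqref{E:power} are the cores of disjoint flat cylinders in $X_0$, each of modulus at least $\frac1{50}$. Consequently $d_{wp}(X_0,TX_0)\le4\sqrt{4\pi(x+n)}$.
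\end{lemma}

\begin{proof}
In this proof, horizontal distances are measured in the coordinate $p$. Let $c\times\{s\}$ be a lift of $C_i$ with $0<s\le N$, and let $A\subset\hat Y$ be the vertical cylinder with core $c$. By \eqref{E:widths}, $A$ extends to distance $y_i/2\ge n/24$ on each side of $c$.

For $0\le s'\le s$, let $c(s')$ be the vertical leaf of $A$ at distance $\vartheta(s-s')$ from $c$, on the side where $\tau$ is larger. This leaf exists because $\vartheta s\le n/50$. On it we have
\[
\tau+s'\equiv\frac x2-(1-\vartheta)(s-s') \mod x,\qquad\text{and}\qquad 0\le(1-\vartheta)(s-s')\le\frac x{50}.
\]
So $c(s')$ never meets $P_{s'}$. Transporting $c$ to time $0$ therefore gives the curve $c(0)\subset X_0$.

Consider the union of the vertical leaves within distance $h/50$ of $c(0)$. It lies within $n/25$ of $c$, so it is a cylinder contained in $A$. On it, $\tau$ is within $x/25$ of $x/2$, so it misses $P_0$. In the flat metric of $X_0$ it has width $\frac1{25}$ and circumference at most $2$, so its modulus is at least $\frac1{50}$.

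Cylinders constructed in different $A$ are disjoint. If two lifts give the same $A$, then their times differ by a nonzero multiple of $x$. Their curves $c(0)$ are then at distance at least $\vartheta x=h$, and again the cylinders are disjoint. The reciprocals of the moduli add up to at most $100N\le2(x+n)$, and Lemma~\ref{L:shear} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:one manifold}]
Suppose that $x+n\ge50$. By \eqref{E:power} and the last two lemmas,
\[
N\nwp\phi\le d_{wp}(X_0,\rho^NTX_0)=d_{wp}(X_N,TX_0)\le35\sqrt{x+n}.
\]
We have $N\ge(x+n)/100$ and $|\chi(S_{g,n})|=2x+n\le2(x+n)$. Hence
\[
\sqrt{|\chi(S_{g,n})|}\,\nwp\phi\le5000
\]
for all large $k$.

There are finitely many pairs $(x,n)$ with $x+n<50$. For each of them, use \eqref{E:power} with $N=1$. Applying Lemma~\ref{L:shear} to a collar of each of the two twisting curves in turn bounds $d_{wp}(X_0,\phi X_0)$ independently of $k$. Enlarge $L$ to cover these cases.
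\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:systole}]
The lower bound follows from Theorem~\ref{T:bounds} and the positive lower bound on the volumes of hyperbolic $3$--manifolds. For $g\ge2$ and $n\ge3$, the upper bound is Theorem~\ref{T:one manifold}. For $g=0$, and for $g\ge2$ with $n\le2$, it follows from Theorems~\ref{T:bounds} and~\ref{T:entropy}.

For $g=1$ we repeat the construction with $x=1$, taking $Y$ to be the torus made from one rectangle of width $n\ge1$, punctured at its corner. There is now a single vertical curve $c_1$. The manifold $M_\infty$ is the complement of three disjoint coordinate circles in the $3$--torus. This is the complement of the Borromean rings, so it is hyperbolic. The fiber $\hat Y\ssm P_0$ is $S_{1,n+1}$. The additional puncture lies on the boundary of every cylinder of $Y$, so it misses all the cylinders used above. Lemmas~\ref{L:horizontal} and~\ref{L:vertical} therefore hold as before, with $N$ curves in place of $2N$, and give $\sys(1,n+1)=O(1/\sqrt n)$. Finally, enlarge $C$ to cover $S_{1,1}$.
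\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:boundary}]
Fix a large $k$, and consider the fibers $S_{2,n}$ of $M_k$ given by Theorem~\ref{T:one manifold}. After passing to a subsequence, they lie over one fibered face and converge projectively to a point of its closure. Their normalized entropies tend to infinity by Theorem~\ref{T:entropy}. By Theorem~\ref{T:fried}, normalized entropy is continuous on the open face, so the limit lies in the boundary.
\end{proof}

\begin{remark}
Three questions are not settled here. The reciprocal of entropy is strictly concave and real analytic on a fibered face \cite{Mat,McM}, and we have not proved either property for $1/\mathfrak w^2$. We have not characterized the boundary points near which normalized WP length stays bounded. Finally, Theorem~\ref{T:concave} treats one manifold at a time. To combine it with \cite{LMST} into an exact description of all of $\Phi_{wp}(L)$, one would also need to know how $\mathfrak w$ behaves under long Dehn fillings.
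\end{remark}

\end{document}
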